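# On the approximation of elliptic integrals and of values of elliptic functions by rational numbers

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

Let $\wp,\zeta,\sigma$ be the Weierstrass functions of a lattice $\Lambda$ whose invariants $g_2,g_3$ are rational. Let $\omega$ be a non-zero period, and let $\eta=\zeta(z+\omega)-\zeta(z)$ be the corresponding quasi-period. Schneider [Sc 1937] showed that no non-trivial linear form $a\omega+b\eta+c$ with integer coefficients vanishes. When $\omega$ and $\eta$ are real, the box principle produces small values of such forms. Are there essentially smaller ones? We prove that there are not. Complex multiplication is nowhere assumed.

**Theorem 1 (Main Theorem).** *For every $\varepsilon>0$ there is $C=C(\Lambda,\omega,\varepsilon)>0$ such that, for all integers $a,b,c$ with $q=\max(|a|,|b|)\ge1$,*
$$|a\omega+b\eta|\ge Cq^{-1-\varepsilon},\tag{1.1}$$
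$$|a\omega+b\eta+c|\ge Cq^{-2-\varepsilon}.\tag{1.2}$$

For real $\omega$ and $\eta$ both exponents are best possible. The constant $C$ is not effective.

The *irrationality exponent* $\mu(\xi)$ of a real irrational number $\xi$ is the supremum of the $\nu$ for which $|\xi-p/q|<q^{-\nu}$ has infinitely many solutions. We apply Theorem 1 to the complete integrals
$$K=\int_0^{\pi/2}\frac{d\phi}{\sqrt{1-k^2\sin^2\phi}},\qquad E=\int_0^{\pi/2}\sqrt{1-k^2\sin^2\phi}\,d\phi .$$

**Theorem 2.** *Let $k^2$ be rational, $0<k^2<1$.*

1) *We have $\mu(E/K)=2$.*

2) *For every $\varepsilon>0$, the inequality $\max(|K-p/q|,|E-p'/q|)<q^{-3/2-\varepsilon}$ has only finitely many solutions.*

3) *We have $\mu(K)\le3$ and $\mu(E)\le3$.*

Choose the lattice for which $4x^3-g_2x-g_3$ has the roots
$$e_1=(2-k^2)/3,\qquad e_2=(2k^2-1)/3,\qquad e_3=-(1+k^2)/3 .$$
It has the period $\omega=2K$, with $\eta=2(E-e_1K)$. Assertion 1) follows from (1.1), and assertion 3) from (1.2). Assertion 2) follows from (1.2) by Khintchine's transference principle.

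**Theorem 3.** *Suppose that $j(\tau)$ is rational and different from $0$ and $1728$. Let $E_2,E_4,E_6$ be the normalized Eisenstein series. If the number $E_2(\tau)E_4(\tau)/E_6(\tau)$ is real, its irrationality exponent is $2$.*

Indeed, some lattice $\omega(\mathbb Z+\mathbb Z\tau)$ has rational invariants, and the number in question equals $2g_2\eta/(3g_3\omega)$.

A second determinant gives a result on the values of $\wp$ itself.

**Theorem 4.** *If $g_2$, $g_3$ and $r\ne0$ are rational, then $|\wp(r)-p/q|>q^{-70}$ for all integers $p$ and all sufficiently large $q$.*

Assertions 1) and 2) of Theorem 2, and Theorem 3, are final. Assertion 3) of Theorem 2 and Theorem 4 fall short of the expected exponent, which is $2$.

Transcendence measures for these numbers have a long history; see Reyssat [Re 1980] and Chudnovsky [Ch 1984]. The theory of linear forms in logarithms gives effective bounds of the shape $q^{-C}$ ([Ga 2005], [DH 2009]). There $C$ is very large and, in the case of periods, depends on the curve.

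In 2026 OpenAI proved that $\mu(\pi)=2$ [O 2026]. The method was extended to logarithms of rational numbers in [LJZ 2026] and [Ch 2026a]. For linear forms in such logarithms, [Ch 2026b] reaches the optimal exponent when there is a constant term, and loses one unit when there is none. We know of no published elliptic counterpart of these results. The manuscripts on Schanuel's conjecture and on periods announced in December 2026 (see [Fe 2026]) were not available to us and are not used.

The Main Theorem is proved with an interpolation determinant in the sense of Laurent [La 1994]. From [O 2026] we take the simplices with separated weights, the passage from an inequality on curves to an interpolation theorem, and the truncation of primitives. Separated weights go back to Roth [Ro 1955]. The use of an algebraic local parameter to control denominators is due to Chudnovsky [Ch 1984].

The step that saves one unit in (1.1) is the following. When $a\omega+b\eta$ is small, $az+b\zeta(z)$ is close to a multiple of the periodic function $\zeta(z)-\eta z/\omega$. We therefore interpolate at a single point, and estimate the determinant with Fourier series in place of Taylor series.

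In §2 we prove a multiplicity estimate, and in §3 an interpolation lemma. The analytic lemmas are in §4. The Main Theorem is proved in §5 and Theorem 4 in §6.

## §2. Multiplicity estimate

Put $t=\wp/\wp'$ and $s=1/\wp'$. These functions parametrize the smooth affine curve
$$\Gamma:\quad s=4t^3-g_2ts^2-g_3s^3 .$$
It is the elliptic curve $\overline\Gamma$ with its three points of order two removed. The function $t$ is a local parameter at the origin $O=(0,0)$.

Put $Z=\zeta+2\wp^2/\wp'$. Then $Z(0)=0$, $Z(z+\omega)=Z(z)+\eta$ and $Z'\in\mathbb Q[\Gamma]$. The only singularities of $Z$ are at most simple poles at the zeros of $\wp'$.

The functions $t(z+z')$, $s(z+z')$ and $Z(z+z')-Z(z)-Z(z')$ are rational on $\Gamma\times\Gamma$ and regular at $(O,O)$. Hence there are polynomials $R_0,\dots,R_3$ in $t(z),s(z)$, with coefficients in $\mathbb C[[z']]$, such that
$$t(z+z')=\frac{R_1}{R_0},\qquad s(z+z')=\frac{R_2}{R_0},\qquad Z(z+z')-Z(z)=\frac{R_3}{R_0},\tag{2.1}$$
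and $R_0\neq0$ at $z=z'=0$. Let $C_0\ge1$ bound their degrees.

Fix positive integers $m,J,w_0,v_0$ and a rational $\theta\in(1/2,1)$ with
$$w_0\ge2,\qquad v_0>2C_0,\qquad Jw_0\theta^m\le1.\tag{2.2}$$
Choose $\delta>0$ with $(1+2\delta)^{m+1}<2$ and $(1+\delta)\theta\le1$, and put $\Xi=(m!)^2(m/\delta\theta)^m$. Let $w_1,\dots,w_m$ be positive integers such that the numbers $v_i=w_i/\theta$ are integers and
$$w_1>\max(\Xi v_0,\,2C_0w_0),\qquad w_{i+1}>\Xi w_i\quad(1\le i<m).\tag{2.3}$$

The *weighted degree* of $X^\alpha$ is $w\cdot\alpha=\sum_{i\ge1}w_i\alpha_i$. Let $\mathcal P(H)$ be the span of the monomials $t^hs^{h'}X^\alpha$ with $h+h'\le H/w_0$ and $w\cdot\alpha\le H$.

Let $F_1,\dots,F_m$ be non-zero linear combinations of $z$ and $Z(z)$. No $F_i$ is an elliptic function, by Legendre's relation. On $V=\Gamma\times\mathbb A^m$ we have the commuting vector fields
$$\partial_0=\frac d{dz}+\sum_{i=1}^mF_i'\frac{\partial}{\partial X_i},\qquad \partial_i=\frac{\partial}{\partial X_i}\quad(1\le i\le m).$$
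The *weight* of $\partial^\kappa=\partial_0^{\kappa_0}\cdots\partial_m^{\kappa_m}$ is $\sum_{i\ge0}v_i\kappa_i$.

The next lemma is a form of the product theorem [Fa 1991]. The lower bound for the length in its proof is the usual one; compare [Ph 1986].

**Lemma 1.** 1) *Let $P\ne0$ be a regular function on $V$, of weighted degree $\le H$ in $X$. Its derivatives of weight $\le\delta H$ cannot all vanish on an irreducible curve $\mathcal C$ that dominates $\Gamma$.*

2) *Let $P\ne0$ be a polynomial on $\mathbb A^m$ of weighted degree $\le H$. If its derivatives of weight $\le\delta H$ all vanish on an irreducible curve $\mathcal C$, then some $X_i$ is constant on $\mathcal C$.*

**Proof.** Suppose that 1) is false. For $0\le k\le m$ let $\mathcal F_k$ be the set of derivatives of $P$ of weight $\le k\delta H/m$. Let $d_k$ be the largest dimension of a component of the zero set of $\mathcal F_k$ that contains $\mathcal C$.

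Since $m\ge d_0\ge\dots\ge d_m\ge1$, two consecutive $d_k$ are equal. So for some $k$ there is a component $W\supset\mathcal C$ of the zero set of $\mathcal F_k$ on which $\mathcal F_{k+1}$ vanishes. Let $r\ge1$ be its codimension, $\mathcal O$ the local ring of $V$ along $W$, and $\ell$ the length of $\mathcal O/(\mathcal F_k)$.

Call $I\subset\{0,\dots,m\}$ a *basis* if the $\partial_i$, $i\in I$, give a basis of the normal space to $W$ at its generic point. Since $W$ dominates $\Gamma$, there are bases not containing $0$.

Let $I$ be such a basis. Then $\mathcal O$ is the localization, at a maximal ideal, of the polynomial ring in the $X_i$, $i\in I$, over the field $\mathbb C(\Gamma)(X_l:l\notin I)$. Apply the multihomogeneous Bézout inequality to $r$ general linear combinations of the members of $\mathcal F_k$. It gives
$$\ell\le r!\prod_{i\in I}(H/w_i).$$

Let $I'$ be any basis, and let $\Sigma$ be the set of $\kappa\in\mathbb N^{I'}$ of weight $\le\delta H/m$. The map
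$$f\longmapsto\sum_{\kappa\in\Sigma}(\partial^\kappa f)|_W\,\frac{Y^\kappa}{\kappa!}$$
is a ring homomorphism from $\mathcal O$ to $\mathbb C(W)[Y]/(Y^\kappa:\kappa\notin\Sigma)$, and it kills $\mathcal F_k$. It is onto on residue fields and on cotangent spaces, and its target is Artinian. Hence it is onto, and
$$\ell\ge|\Sigma|\ge\frac1{r!}\prod_{i\in I'}\frac{\delta H}{mv_i}.$$

Suppose that $\partial_l$ is not tangent to $W$ for some $l\notin I$. Then $I'=(I\setminus\{i\})\cup\{l\}$ is a basis for some $i\in I$. If $l=0$, the two bounds for $\ell$ give $w_i\le\Xi v_0$. If $l\geq1$, they give $w_i\le\Xi w_l$ and, after exchanging $I$ and $I'$, also $w_l\le\Xi w_i$. Both conclusions contradict (2.3).

Thus the $\partial_l$, $l\notin I$, span the generic tangent space of $W$. For $i\in I$ we obtain $dX_i=F_i'\,dz$ on $W$. Restrict this identity to a general curve in $W$ and take the trace to $\Gamma$. It shows that $F_i$ is elliptic, a contradiction.

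For 2), repeat the argument without $\Gamma$ and $\partial_0$. It gives $dX_i=0$ on $W$ for $i\in I$. This proves Lemma 1.

## §3. Interpolation

Take $J$ points $(O;x_{j1},\dots,x_{jm})$ of $V$, $0\le j<J$, which we call the *centres*. We assume that, for each $i$, the $J$ numbers $x_{ji}$ are distinct. At the $j$-th centre we use the formal coordinates
$$t,\qquad U_i=X_i-x_{ji}-F_i(z)\quad(1\le i\le m),$$
with weights $v_0,v_1,\dots,v_m$. The *order* of a function at a centre is the least weight of a monomial in its expansion. Applying $\partial_i$ lowers the order by at most $v_i$.

For an irreducible curve $\mathcal C\subset V$ put
$$\deg\mathcal C=\sum_{\mathfrak p}\left(\frac{\max(0,-\operatorname{ord}_{\mathfrak p}t,-\operatorname{ord}_{\mathfrak p}s)}{w_0}+\max\Bigl(0,\max_i\frac{-\operatorname{ord}_{\mathfrak p}X_i}{w_i}\Bigr)\right),$$
$$e(\mathcal C)={\sum_{\mathfrak p}}'\min\left(\frac{\operatorname{ord}_{\mathfrak p}t}{v_0},\min_i\frac{\operatorname{ord}_{\mathfrak p}U_i}{v_i}\right).$$
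The first sum is over all places of $\mathbb C(\mathcal C)$, and the second is over the places above the centres.

An element of $\mathcal P(H)$ has at most $H\deg\mathcal C$ poles on $\mathcal C$. A function of order $\ge H'$ at every centre has at least $H'e(\mathcal C)$ zeros on $\mathcal C$.

**Lemma 2.** *Every irreducible curve $\mathcal C\subset V$ satisfies $(1+\delta)e(\mathcal C)\le\deg\mathcal C$.*

**Proof.** Suppose that $\mathcal C$ violates the inequality. Then it passes through a centre, and it has the following property.

$(*)$ *Every element of $\mathcal P(H)$ of order $\ge(1+\delta)H$ at all the centres vanishes on $\mathcal C$.*

Assume first that $\mathcal C$ dominates $\Gamma$. We look for a polynomial $P(t,X)\ne0$ of degree $\le H/(2C_0w_0)$ in $t$, of weighted degree $\le H$ in $X$, and of order $\ge(1+2\delta)H$ at all the centres. As $H\to\infty$, the ratio of the number of equations to the number of unknowns tends to
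$$\frac{2C_0Jw_0\theta^m(1+2\delta)^{m+1}}{(m+1)v_0}<1 .$$
So $P$ exists for large $H$. By (2.3), its total degree $n$ is at most $H/(C_0w_0)$.

Consider the series
$$R_0^n\,P\bigl(t(z+z'),\,X+F(z+z')-F(z)+Y\bigr)=\sum_{\tau,\beta}P_{\tau\beta}\,z'^{\tau}Y^\beta .$$
By (2.1), every $P_{\tau\beta}$ lies in $\mathcal P(H)$. By Taylor's formula, $P_{\tau\beta}$ is a combination of the $\partial_0^{\tau'}\partial^\beta P$, $\tau'\le\tau$, with regular coefficients. The coefficient for $\tau'=\tau$ is non-zero at the centres.

By $(*)$, the $P_{\tau\beta}$ with $(\tau,\beta)$ of weight $\le\delta H$ vanish on $\mathcal C$. By induction on $\tau$, so do the corresponding derivatives of $P$. This contradicts Lemma 1.

Hence $\mathcal C\subset\{O\}\times\mathbb A^m$. If $\mathcal C$ passes through only one centre, a non-constant coordinate $X_i$ gives
$$e(\mathcal C)\le\frac{\deg(X_i|_{\mathcal C})}{v_i}\le\theta\deg\mathcal C,$$
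which is excluded. So $\mathcal C$ passes through two centres, and no $X_i$ is constant on it.

Since $J\theta^m(1+2\delta)^m<1$, for large $H$ there is a polynomial $P(X)\ne0$ of weighted degree $\le H$ and of order $\ge(1+2\delta)H$ at the centres, the order now being taken in the fibre. The count of zeros and poles shows that its derivatives of weight $\le\delta H$ vanish on $\mathcal C$. This contradicts the second part of Lemma 1, and Lemma 2 is proved.

**Lemma 3.** *Let $H$ be a sufficiently large multiple of $H_0=\prod_{i=0}^mv_iw_i$. Then the coefficients of weight $<H$ of an element of $\mathcal P(H)$ can be prescribed arbitrarily at all the centres.*

**Proof.** Embed $V$ in a projective space by the monomials of $\mathcal P(H_0)$. Let $\overline V$ be its closure and $\mathcal L$ the hyperplane bundle. Let $\mathcal I$ be the ideal sheaf, trivial outside the centres, whose completion at each centre is generated by $t^{H_0/v_0}$ and the $U_i^{H_0/v_i}$. Let $\pi$ be the blow-up of $\mathcal I$, with exceptional divisor $\mathcal E$.

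On the strict transform of the closure of a curve $\mathcal C\subset V$, the degrees of $\pi^*\mathcal L$ and $\mathcal E$ are $H_0\deg\mathcal C$ and $H_0e(\mathcal C)$. Curves in the boundary do not meet $\mathcal E$, and $-\mathcal E$ is $\pi$-ample. So $\pi^*\mathcal L-(1+\delta)\mathcal E$ is nef, by Lemma 2. For small $\epsilon>0$ the class $\pi^*\mathcal L-\epsilon\mathcal E$ is ample. Hence $\pi^*\mathcal L-\mathcal E$ is ample.

For large $n$ we have $\pi_*\mathcal O(-n\mathcal E)=\mathcal I^n$, and the higher direct images vanish ([Lz 2004], Lemma 5.4.24). Serre's vanishing theorem now gives $H^1(\overline V,\mathcal L^n\otimes\mathcal I^n)=0$ for large $n$. Thus sections of $\mathcal L^n$ can be prescribed modulo $\mathcal I^n$.

For large $n$ these sections come from $\mathcal P(nH_0)$. Every element of $\mathcal I^n$ has order $\ge nH_0$ at the centres. This proves Lemma 3.

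## §4. Analytic upper bound

**Lemma 4.** *Let $S\ge2$ be an integer, and let $H\ge S$, $B\ge1$ and $J\in\{1,S\}$. There is a space $\mathcal T$ of entire functions, of dimension at most $5BHJ/S$, with the following property.*

*Let $g$ be an entire map to $\mathbb C^N$, equipped with any norm, such that $\|g(u)\|\le e^{BH}$ for $|u|\le3S$. If $J=1$, assume that $g$ has period $1$. Then some map $\tilde g$ with coordinates in $\mathcal T$ satisfies*
$$\|g(j+u)-\tilde g(j+u)\|\le e^{-H}\qquad(0\le j<J,\ |u|\le1).$$

**Proof.** If $J=S$, take the Taylor polynomial of degree $<n=\lceil3BH\rceil$. On $|u|\le S$ the error is at most $\frac32e^{BH}3^{-n}\le e^{-H}$.

If $J=1$, keep the Fourier terms of index $|k|\le n=\lceil BH/S\rceil$. Integration over the segments $[0,1]\pm iS$ bounds the $k$-th coefficient by $e^{BH-2\pi|k|S}$. On $|\operatorname{Im}u|\le1$ the error is therefore at most $2e^{BH}\sum_{k>n}e^{-\pi kS}\le e^{-H}$. This proves Lemma 4.

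We treat error terms by expanding a perturbed determinant along its rows, as in [NW 1996], Lemma 3.

**Lemma 5.** *Let $M'$ and $M''$ be $L\times L$ matrices, with $\operatorname{rank}M'\le\rho L$. Suppose that their entries are bounded by $Q$ and $\epsilon Q$ respectively, where $0<\epsilon\le1$. Then*
$$|\det(M'+M'')|\le(2LQ)^L\epsilon^{(1-\rho)L}.$$

**Proof.** The determinant is a sum of $2^L$ determinants, each row of which comes from $M'$ or from $M''$. Those with more than $\rho L$ rows from $M'$ vanish. Each of the others is at most $L!\,Q^L\epsilon^{(1-\rho)L}$ in absolute value.

## §5. Proof of the Main Theorem

Replacing $\omega$ by $2\omega$, we may assume that $\omega\in2\Lambda$. We show that
$$|a\omega+b\eta+c|<q^{1-\kappa-\varepsilon},\qquad q=\max(|a|,|b|)\ge1,\tag{5.1}$$
has only finitely many integer solutions in each of the two cases
$$\kappa=2,\quad c=0;\qquad\qquad\kappa=3,\quad c\ne0 .$$
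This suffices, because the multiples of a vanishing form would give infinitely many solutions.

Suppose that in one of these cases there are solutions with arbitrarily large $q$. The constants $C_1,C_2,\dots$ below depend only on $\Lambda$ and $\omega$.

a) *Construction of a non-zero determinant.*

Put $\nu=\kappa+\varepsilon/2$. The quotient $(\theta^{1-1/\kappa}-\theta)/(1-\theta)$ tends to $1/\kappa$ as $\theta\to1$. So we can fix a rational $\theta\in(1/2,1)$ and a real $A$ such that
$$\theta<A<\theta^{1-1/\kappa},\qquad 1-\theta<\lambda:=\nu(A-\theta)\le1.\tag{5.2}$$
Let $m$ be a large integer, and put
$$S=[\theta^{-m/\kappa}],\qquad J=S^{\kappa-2},\qquad w_0=S^2,\qquad v_0=m .$$
Then $S\ge m$, and (2.2) holds.

Choose solutions $(a_i,b_i,c_i)$ of (5.1), $1\le i\le m$, one after another, with $q_i=\max(|a_i|,|b_i|)$. Let $w_i$ be the least multiple of the numerator of $\theta$ that is $\ge\log q_i$. If the $q_i$ are large and increase fast enough, then (2.3) holds and
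$$\epsilon_i=\frac{a_i\omega+b_i\eta+c_i}{q_i}\quad\text{satisfies}\quad|\epsilon_i|\le e^{-\nu w_i}.\tag{5.3}$$
Put
$$F_i=\frac{a_iz+b_iZ(z)}{q_i},\qquad x_{ji}=-\frac{jc_i}{q_i}.$$
These data satisfy the assumptions of §3. They now stay fixed, while $H$ tends to infinity through the multiples of $H_0$.

Form a matrix whose columns correspond to the monomials $P$ of $\mathcal P(H)$. Its rows correspond to the triples $(j,\tau,\beta)$ with
$$0\le j<J,\qquad m\tau+w\cdot\beta/\theta<H .$$
Its entries are the coefficients of $t^\tau U^\beta$ in $P(t,s,x_j+F+U)$.

By Lemma 3 the rows are independent. Let $L$ be their number, and let $\Delta$ be a non-zero $L\times L$ minor. Counting the lattice points of a simplex, we find
$$L\sim\frac{J\theta^mH^{m+1}}{(m+1)!\,m\,w_1\cdots w_m},\qquad \frac1{LH}\sum_{\text{rows}}w\cdot\beta\longrightarrow\frac{\theta m}{m+2}.\tag{5.4}$$

b) *Upper bound for $|\Delta|$.*

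Write $z=\omega u$, and put
$$\varphi(u)=-\tfrac12\sigma(z)^3\wp'(z)e^{-3\eta\omega u^2/2},\qquad \psi(u)=Z(z)-\eta u,\qquad G_i(u)=\frac{b_i\psi(u)-c_iu}{q_i}.$$
Then $\varphi(0)=1$. The functions $\varphi$, $\varphi t$, $\varphi s$ and $\varphi\psi$ are entire, have period $1$, and are bounded by $\exp O(1+|u|^2)$. By periodicity they are bounded by $\exp O(1+|\operatorname{Im}u|^2)$. We also have the identity
$$x_{ji}+F_i(\omega u)=G_i(j+u)+\epsilon_iu.\tag{5.5}$$

Each monomial $P$ has total degree at most $D=[2H/S^2]$. Define entire functions $g_{P,\gamma}$, $|\gamma|\le D$, by
$$\varphi(u)^D\,P(t,s,G(u)+U)=\sum_\gamma g_{P,\gamma}(u)\,U^\gamma .$$
Since $|c_i|/q_i\le1+|\omega|+|\eta|$, the $\ell^1$-norm of the vector $g_P=(g_{P,\gamma})$ satisfies
$$\|g_P(u)\|\le e^{C_1D(1+|\operatorname{Im}u|^2)}(1+|u|)^D .$$
This is at most $e^{C_2H}$ for $|u|\le3S$, with $C_2\ge1$. It is at most $e^{C_3H/m}$ on the discs $|u-j|\le1$, $0\le j<J$.

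When $J=1$, all the $c_i$ vanish, so $g_P$ has period $1$. In both cases, therefore, Lemma 4 with $B=C_2$ supplies an approximation $\tilde g_P$.

By (5.5), the entry in row $(j,\tau,\beta)$ and column $P$ is the coefficient of $t^\tau$ in
$$\varphi(u)^{-D}\sum_{\gamma\ge\beta}\binom\gamma\beta\prod_i(\epsilon_iu)^{\gamma_i-\beta_i}\;g_{P,\gamma}(j+u).\tag{5.6}$$
Here $u=u(t)$ is holomorphic on a fixed disc, on which $|u|\le1$ and $|\varphi(u)|\ge1/2$.

Define a matrix $M'$ by the same formula, with $\tilde g_P$ in place of $g_P$ and with the sum restricted to $w\cdot\gamma\le AH$. Write $\Delta=\det(M'+M'')$.

If $w\cdot\gamma>AH$ and $\gamma\geq\beta$, then (5.3) gives $|\epsilon^{\gamma-\beta}|\le e^{-\lambda H}$. Moreover $\binom\gamma\beta\le2^D$, $\tau\le H/m$ and $\lambda\le1$. Cauchy's inequalities therefore bound the entries of $M'$ by $e^{C_4H/m}$, and those of $M''$ by $e^{C_4H/m-\lambda H}$.

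The columns of $M'$ are the images of the vectors $(\tilde g_{P,\gamma})_{w\cdot\gamma\le AH}$ under one and the same linear map. Hence
$$\operatorname{rank}M'\le\frac{5C_2HJ}{S}\cdot\frac{(1+o(1))(AH)^m}{m!\,w_1\cdots w_m}.$$
By (5.4), for large $H$ this is at most $\rho_mL$, where
$$\rho_m=\frac{6C_2\,m(m+1)}{S}\Bigl(\frac A\theta\Bigr)^m .$$
Since $\log L=O(\log H)$, Lemma 5 gives
$$\frac{\log|\Delta|}{LH}\le-\lambda(1-\rho_m)+\frac{C_4}m+o(1).\tag{5.7}$$

c) *Lower bound for $|\Delta|$.*

The series $s$, $dz/dt$ and $dZ/dt$ belong to $\mathbb Q[[t]]$ and are algebraic. By Eisenstein's theorem there is an integer $N\ge1$, depending only on $\Lambda$, with the following property. The coefficient of $t^n$ in $s$ lies in $N^{-n}\mathbb Z$, and the coefficients of $t^n$ in $z$ and $Z$ lie in $n^{-1}N^{-n}\mathbb Z$.

Put $T_i=\lceil v_i/m\rceil\le3w_i/m$. Let $F_i^*$ consist of the terms of $F_i$ of degree $<T_i$ in $t$. The substitution $U_i\mapsto U_i+F_i-F_i^*$ preserves the ideal of series of order $\ge H$, and it acts unipotently on the quotient. So replacing the $F_i$ by the $F_i^*$ does not change $\Delta$.

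Let $\ell_i\le4^{T_i}$ be the least common multiple of $1,\dots,T_i$. After the replacement, the entry in row $(j,\tau,\beta)$ and column $t^hs^{h'}X^\alpha$ vanishes unless $\alpha\ge\beta$. It becomes an integer when multiplied by $N^\tau\prod_i(q_i\ell_i)^{\alpha_i-\beta_i}$. Therefore
$$\Delta\,N^{\sum\tau}\prod_i(q_i\ell_i)^{n_i}\in\mathbb Z,\qquad n_i=\sum_{\text{columns}}\alpha_i-\sum_{\text{rows}}\beta_i .$$

Since $\Delta\ne0$, every $n_i$ is non-negative. We also have
$$\log(q_i\ell_i)\le(1+5/m)w_i,\qquad \sum_iw_in_i\le LH-\sum_{\text{rows}}w\cdot\beta .$$
Together with (5.4), these estimates give
$$\frac{\log|\Delta|}{LH}\ge-\Bigl(1+\frac5m\Bigr)\Bigl(1-\frac{\theta m}{m+2}\Bigr)-\frac{\log N}m-o(1).\tag{5.8}$$

d) *End of the proof.*

Compare (5.7) with (5.8), and let $H\to\infty$. For every large $m$ we obtain
$$\lambda(1-\rho_m)\le\Bigl(1+\frac5m\Bigr)\Bigl(1-\frac{\theta m}{m+2}\Bigr)+\frac{C_5}m .$$
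By (5.2) we have $A/\theta<\theta^{-1/\kappa}$, so $\rho_m\to0$ as $m\to\infty$. It follows that $\lambda\le1-\theta$, contrary to (5.2). Theorem 1 is proved.

## §6. Proof of Theorem 4

Rescaling the lattice by $1/r$ multiplies $\wp(r)$ by $r^2$. It is therefore enough to exclude the inequality $|\wp(1)-p/q|\ll q^{-70}$ for large $q$.

By Theorem 1 no non-zero period is rational, so $\wp'$ is finite and non-zero at the non-zero integers. We can therefore write $p/q=\wp(1+\epsilon)$, with
$$6|\epsilon|\le q^{-\nu},\qquad\nu=69.99 .$$

For $|j|\le3$ let $Q_j\in\Gamma$ be the point with argument $j(1+\epsilon)$. These points are defined over a field $k$ of degree $\le2$, and the conjugates of $Q_j$ are among $\pm Q_j$. On the plane cubic, $Q_j$ has absolute logarithmic height at most $\frac32j^2\log q+O(1)$.

Fix a large integer $D$, and put $B=2D$. Let $T$ be the largest multiple of $B$ such that $S=51T$ satisfies
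$$S\log T\le4D\nu\log q.\tag{6.1}$$
Put
$$(T_0,T_{\pm1},T_{\pm2},T_{\pm3})=(11T,10T,7T,3T),\qquad n=S/3-7D-1 .$$
Then
$$\sum T_j=S,\qquad\sum T_j^2=437T^2,\qquad\sum j^2T_j=130T .$$
We take $q$ large in terms of $D$. Constants implied by $O$ do not depend on $D$, whereas those implied by $O_D$ may.

a) *Construction of a non-zero determinant.*

Let $f$ run through $3D$ monomials in $t,s$ that form a basis of the polynomials of degree $\le D$ on $\Gamma$. We regard them as functions of the argument.

The columns of our matrix correspond to the products $X^if$, $0\le i<n$. The rows correspond to the triples $(j,\tau,b)$ with $\tau/T_j+b/B<1$. The entries are the coefficients of $z^\tau u^b$ in
$$(j+z)^i\,f\bigl(j(1+\epsilon)+z+u\bigr).\tag{6.2}$$
They lie in $k$.

We show that the columns are independent, by an argument in the style of Dyson's lemma (compare [Vo 1989]). Let $\operatorname{val}_j$ be the order at $(j,Q_j)$ for which $z$ has weight $1$ and $u$ has weight $\lambda_j=T_j/B$. The substitution $u=u_1^{\lambda_j}$ shows that two local equations $g,g'$ have intersection number at least $\operatorname{val}_j(g)\operatorname{val}_j(g')/\lambda_j$.

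A relation between the columns gives a divisor on $\mathbb P^1\times\overline\Gamma$ with $\operatorname{val}_j\ge T_j$ for all $j$. Let $e_j$ be the multiplicity in it of the fibre $X=j$. After removing all fibres of $X$, we are left with a divisor $Y$ such that
$$Y^2\le6D\Bigl(n-\sum e_j\Bigr),\qquad V_j:=\operatorname{val}_j(Y)\ge T_j-e_j .$$
Its components have multiplicity at most $3D$.

The vector field $\partial=\partial/\partial X+d/dz$ is regular on the surface, and it lowers $\operatorname{val}_j$ by at most $1$. It is tangent to no component $\mathcal C$ of $Y$, since $dX$ has poles on $\mathcal C$ and $dz$ has none. Hence it defines a non-zero section of $\mathcal O(\mathcal C)|_{\mathcal C}$, and
$$\mathcal C^2\ge\sum_j\frac{\operatorname{val}_j(\mathcal C)\bigl(\operatorname{val}_j(\mathcal C)-1\bigr)}{\lambda_j}.$$
Adding the intersections between distinct components, we get
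$$Y^2\ge\sum_j\frac{V_j(V_j-3D)}{\lambda_j}\ge\sum_j\frac{T_j(T_j-3D)-2T_je_j}{\lambda_j}=2D(S-21D)-4D\sum e_j .$$
This gives $n\ge S/3-7D$, which is false. So the columns are independent.

There are $L=3Dn=SD-O(D^2)$ columns and $SD+S/2$ rows. Order the rows of each block $j$ by increasing $\tau+b$, and place the blocks one after another. Keep a row if it is independent of all earlier rows. This gives a minor $\Delta\ne0$, with $L_j=DT_j+O(T)$ rows in block $j$. Summing over these rows, we have
$$\sum\tau\le DT_j^2/3+O(T^2),\qquad\sum b\le T_jB^2/6.\tag{6.3}$$

Suppose that all the series (6.2) at $j$ are multiplied by one power series with constant term $e\ne0$. Each row of that block then becomes $e$ times itself, plus a combination of earlier rows. By our choice of rows, $\Delta$ is multiplied by $e^{L_j}$.

b) *The finite places.*

Let $v$ be a place of $k$ above a prime $l$, with $|l|_v=1/l$. At $Q_j$ we change to a standard affine chart of the plane in which $Q_j$ is $v$-integral. By the last remark, this costs a factor $\max(1,|t(Q_j)|_v,|s(Q_j)|_v)^{DL_j}$.

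On each chart $d/dz$ is a polynomial vector field with coefficients in $N^{-1}\mathbb Z$, for a fixed integer $N$. Put
$$\rho_l=|N|_l\,l^{-1/(l-1)}\quad(l\le S),\qquad\rho_l=|N|_l\quad(l>S).$$
In the new chart, and for $\tau,b<S$, the coefficient of $z^\tau u^b$ in $z^{i'}f$ has absolute value at most $\rho_l^{\,i'-\tau-b}$.

The columns of block $j$ are integral combinations of the columns coming from the series $z^{i'}f$. Any $L_j$ distinct pairs $(i',f)$ satisfy $\sum i'\ge L_j^2/(6D)-L_j$. By (6.3), every maximal minor of the block is therefore at most $\rho_l^{-DT_j^2/6-O(T^2)}$.

Now apply Laplace's expansion and the estimate $\sum_l\log(1/\rho_l)=\log T+O(1)$. With $n_v=[k_v:\mathbb Q_l]/[k:\mathbb Q]$ we obtain
$$\sum_{v\nmid\infty}n_v\log|\Delta|_v\le\Bigl(\frac{437}6DT^2\log T+195D^2T\log q\Bigr)\bigl(1+O(1/D)\bigr).\tag{6.4}$$

c) *The infinite places.*

The points $\pm Q_j$ stay in a compact subset of $\Gamma(\mathbb C)$. Hence $\log|\Delta|\le O_D(T^2)$ under every embedding of $k$. Under the given embedding we can do better.

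Replace $f$ by the entire function $\hat f=(\sigma^3\wp')^Df$. This changes $\log|\Delta|$ by $O_D(T)$. The rows of block $j$ are now Taylor coefficients of $z^i\hat f(z+u)$ at the point $(j,j\epsilon)$.

Put $R=\sqrt T$. At the origin, the coefficient of $z^hu^a$ in this function is at most $R^{i-h}e^{O(DT)}$. By (6.1) we have $6|\epsilon|\le R^{-S/B}$. So this coefficient enters row $(j,\tau,b)$ with a factor of size at most $4^h2^bR^{-(a-b)S/B}$.

Give $(h,a)$ the weight $\varpi=h+aS/B$. The Cauchy–Binet formula yields
$$|\Delta|\le e^{O_D(T^2)}\,R^{\sum i+(S/B)\sum b}\sum_I(4/R)^{\sum_I\varpi},$$
where $I$ runs through the sets of $L$ distinct pairs $(h,a)$. Here $\sum i\le DS^2/6$, and $(S/B)\sum b\le DS^2/3$ by (6.3).

For $x\le S$ there are at most $Dx^2/S+O(T)$ pairs of weight $\le x$. Therefore
$$\sum_I\varpi\ge\int_0^S\bigl(SD-Dx^2/S\bigr)\,dx-O(T^2)=\tfrac23DS^2-O(T^2).$$
Since $\sum_I2^{-\sum_I\varpi}\le4^L$, we conclude that
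$$\log|\Delta|\le-\tfrac1{12}DS^2\log T\,\bigl(1+O(1/D)\bigr).\tag{6.5}$$

d) *End of the proof.*

In the product formula the given embedding has weight at least $1/2$. The ratio of the two sides of (6.1) tends to $1$. Combine (6.4) and (6.5), and divide by $DS^2\log T$. Letting $q\to\infty$ and then $D\to\infty$, we get
$$\frac1{24}\le\frac{437}{6\cdot51^2}+\frac{3\cdot130}{8\cdot51\,\nu}.$$
This means that $\nu\le59670/853<69.96$, a contradiction. Theorem 4 is proved.
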